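\documentclass[11pt]{amsart}
\usepackage[a4paper,margin=1.05in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[plainpages=false]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\DeclareMathOperator{\TR}{tr}
\DeclareMathOperator{\AD}{ad}
\DeclareMathOperator{\MTW}{MTW}
\newcommand{\SSS}{\mathfrak S}

\begin{document}

\title[Stable MTW positivity and global regularity]
{Stable Ma-Trudinger-Wang positivity on quotients of Lie groups
and Caffarelli estimates across the cut locus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a Riemannian quotient of a compact Lie group with
bi-invariant metric satisfies the strong Ma-Trudinger-Wang condition
exactly when its sectional curvature is positive, and that the condition
then survives $C^4$ perturbations of the metric. We also prove global
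$W^{2,p}$ and $C^{2,\alpha}$ estimates for transport potentials with
continuous and H\"older densities, on every closed manifold satisfying
the weak condition in its uniform form $\MTW(0,C_0)$. Conjugate cut
points are allowed throughout.
\end{abstract}
\maketitle

\section{Introduction}

Let $(M,g)$ be a smooth closed connected Riemannian manifold of dimension
$n\ge2$, and let $c=d^2/2$. The optimal map between two positive
probability densities $\rho_0,\rho_1$ is $T=\exp\nabla u$, where the
potential $u$ is a supremum of functions $-c(\cdot,y)+a$ \cite{McCann}.
We study the equation
\begin{equation}\label{eq:problem}
 \det\left[\nabla^2u+H(x,\nabla u)\right]
 =\frac{\rho_0}{J(x,\nabla u)\,\rho_1\circ T}\quad\hbox{on }M,
\end{equation}
in which
\[
 H(x,p)=\nabla_x^2c(x,\exp_xp),\qquad J(x,p)=\det(d\exp_x)_p .
\]
The matrix $H$ is defined for $p$ in the open injectivity domain
$I(x)\subset T_xM$. At a conjugate point of $\partial I(x)$ it is
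unbounded, and $J$ vanishes.

For smooth costs, the regularity theory rests on the conditions A3s and
A3w of \cite{MTW,TW}; the second is necessary \cite{Loeper}. Under A3w,
Jiang, Liu, Lu and Sun \cite{JLLS} recently extended Caffarelli's
$W^{2,p}$ and $C^{2,\alpha}$ estimates \cite{Caffarelli} up to the
boundary for the Dirichlet problem. See \cite{JLLS} also for the work of
Li, Wang and Wang on the second boundary value problem. On a closed
manifold two further questions arise. Which metrics satisfy these
conditions, and do the estimates survive the singularities of $H$?

Condition A3s is known for spheres \cite{LoeperSphere} and the other
compact rank one symmetric spaces \cite{KM,DR}, and it passes to
Riemannian quotients \cite{KM}. It is stable under $C^4$ perturbation when
no cut point is conjugate \cite{LV}, and near the round sphere
\cite{FR,FRV}; see also \cite{DG}. By Klingenberg's lemma, the first
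stability result applies to no simply connected manifold of positive
curvature and even dimension. Lebedeva, Petrunin and Zolotov \cite{LPZ}
showed that biquotients of compact Lie groups have nonnegative
cross-curvature, which implies A3w but is not an open condition.

Global H\"older estimates for the Hessian are known on flat tori
\cite{Cordero} and on products of round spheres \cite{FKM}, where the
explicit geometry keeps $T$ away from the cut locus. Under A3w alone, two
recent papers of OpenAI \cite{OAI1,OAI2} prove that the injectivity
domains are convex and that $T$ is bi-H\"older. They do not exclude that
$T(x)$ is conjugate to $x$.

\subsection{The a priori class}

Put $\Omega=\{(x,p):p\in I(x)\}$. Up to a constant factor, the
cross-curvature on $\Omega$ is
\[
 \SSS(\xi,\eta)=-\frac{d^2}{ds^2}\Big|_{s=0}
 \langle H(x,p+s\eta)\xi,\xi\rangle .
\]
Condition A3w says that $\SSS\ge0$ for $\xi\perp\eta$. Condition A3s says
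that $\SSS\ge K|\xi|^2|\eta|^2$ for such pairs, with a constant $K>0$.
At $p=0$, $\SSS$ is $2/3$ of the unnormalised sectional curvature.
Our estimates use the following assumptions.
\begin{enumerate}
\item The condition $\MTW(K,C_0)$ of \cite{Villani,LV},
\begin{equation}\label{eq:mtw}
 \SSS(\xi,\eta)\ge K|\xi|^2|\eta|^2
   -C_0|\xi||\eta||\langle\xi,\eta\rangle|
 \quad\hbox{on }\Omega,\hbox{ for all }\xi,\eta,
\end{equation}
holds with $K=0$ and some finite $C_0$.
\item The densities satisfy $0<\lambda\le\rho_0,\rho_1\le\Lambda$ and have
a common concave modulus of continuity $\omega$.
\end{enumerate}
We write $\mathcal D=(M,g,C_0,\lambda,\Lambda,\omega)$, and we normalise
potentials to have mean zero.

On each compact subset of $\Omega$, assumption (1) is equivalent to A3w.
What it adds is that $C_0$ stays bounded near conjugate cut points. It
holds on all manifolds of nonnegative cross-curvature and on all A3w
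manifolds without conjugate cut points. We do not know whether A3w alone
suffices for Theorems~\ref{thm:2} and~\ref{thm:3} below.

We use two consequences of A3w. Every $I(x)$ is convex
\cite[Theorem 1.1]{OAI1}. Moreover, by \cite[Theorem 1.1]{OAI2},
\begin{equation}\label{eq:holder}
 d(T(x),T(x'))\le Cd(x,x')^{\alpha_0},
\end{equation}
where $C$ and $\alpha_0\in(0,1]$ depend only on $M,g,\lambda,\Lambda$.
Neither is needed for Theorem~\ref{thm:1}.

\subsection{Main results}

Call $(M,g)$ a \emph{quotient} if there is a Riemannian submersion
$\pi:G\to M$ from a compact connected Lie group with a bi-invariant
metric. For quotients, the nonlocal fourth-order condition A3s reduces to
a pointwise curvature condition.

\begin{theorem}[Stable positivity]\label{thm:1}
For a quotient $(M,g)$ the following are equivalent.
\begin{enumerate}
\item[(a)] The sectional curvature of $g$ is positive.
\item[(b)] The metric $g$ satisfies A3s.
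\item[(c)] For some $K>0$, every smooth metric in a $C^4$ neighbourhood of
$g$ satisfies $\MTW(K,1)$.
\item[(d)] Every smooth metric in a $C^4$ neighbourhood of $g$ satisfies A3w.
\end{enumerate}
\end{theorem}

\begin{theorem}[Global Sobolev estimate]\label{thm:2}
In the class of Section~1.1, the graph of $\nabla u$ lies in a compact
subset of $\Omega$ depending only on $\mathcal D$. For every $1<p<\infty$,
\[
 \|u\|_{W^{2,p}(M)}\le C(p,\mathcal D).
\]
\end{theorem}

\begin{theorem}[Global H\"older estimate]\label{thm:3}
If in addition $\rho_0,\rho_1\in C^\alpha(M)$ with $0<\alpha<1$, then $T$
is a $C^{1,\alpha}$ diffeomorphism and
\[
 \|u\|_{C^{2,\alpha}(M)}\le
 C(\alpha,\mathcal D,\|\rho_0\|_{C^\alpha},\|\rho_1\|_{C^\alpha}).
\]
\end{theorem}

A Cheeger deformation of a bi-invariant metric is a quotient. Hence
Theorem~\ref{thm:1} applies to the compact rank one symmetric spaces, the
Berger spaces, the Wallach flag manifolds, and the positively curved
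Aloff--Wallach, Eschenburg and Bazaikin spaces; see \cite{Ziller} for
these metrics. In particular, A3s holds on open sets of metrics on
infinitely many homotopy types of simply connected $7$-manifolds. To our
knowledge these are the first simply connected A3s manifolds not
diffeomorphic to rank one symmetric spaces, and stability is new already
for $\mathbb{CP}^2$. Theorems~\ref{thm:2} and~\ref{thm:3} apply to all
these metrics. They also apply to every quotient, and so to all compact
Lie groups with bi-invariant metrics and all compact symmetric spaces.

For Theorem~\ref{thm:1}, we write the index form in a way that is affine
in $p$. This is a concrete form of the submersion from Hilbert space
\cite{TT} used in \cite{LPZ}. A zero of $\SSS$ then persists along a whole
line of velocities, far beyond the cut locus, and yields a flat plane at
infinity. The resulting lower bound is in a norm that does not degenerate
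at conjugate points, as in \cite{FRV} for the sphere, and this makes it
stable.

For Theorem~\ref{thm:2}, we compare $u$ with its Lasry--Lions envelopes
$u_t$ \cite{LL}. Comparison with an envelope through its contact simplex
goes back to \cite{ALL} and is used in \cite{OAI2}. The new ingredient is
a determinant inequality whose constant tends to one on small simplices,
uniformly up to the cut locus. Varying $t$ gives a strict gain in the
manner of \cite{IL}, and $u_t-u$ decays faster than every power of $t$.
This separates $T$ from the cut locus. Conservation of volume then bounds
the sets $\{u_t>u\}$. For Theorem~\ref{thm:3}, the same comparison gives
$u_t=u$ for a fixed $t>0$.

Section~2 contains the estimates up to the cut locus, and Section~3 proves
Theorem~\ref{thm:1}. Sections~4 and~5 prove the two a priori estimates.
The passage to nonsmooth densities is in Section~5.2.

\vskip5pt
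\noindent{\bf AI disclosure:} This manuscript was produced by an AI system.

\section{Preliminary estimates up to the cut locus}

For a symmetric matrix $B$ we write $B[v,w]=\langle Bv,w\rangle$ and
$B[v]=B[v,v]$. Scalars in matrix formulas stand for multiples of the
identity. Tangent spaces along a geodesic are identified by parallel
transport. The letters $c,C$ without arguments denote positive constants.

\subsection{The inverse Hessian}
Assume that the sectional curvature is nonnegative, so that $H\le1$.
Define matrices $E,F$, smooth in $(x,p)\in TM$, by
$Y(1)=FY(0)+EY'(0)$ for Jacobi fields along $\exp_x(sp)$. On $\Omega$ we
have $H=E^{-1}F$.

\begin{lemma}\label{lem:B}
The matrix $N=2E-F$ is invertible near $\overline\Omega$. Thus
$B=N^{-1}E$ is a smooth symmetric extension of $(2-H)^{-1}$, and
$0\le B\le1$ on $\overline\Omega$. For $0<\tau\le1$ we have, on
$\overline\Omega$,
\begin{equation}\label{eq:push}
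 B^\tau(x,p):=(1+\tau)B\Big(x,\frac p{1+\tau}\Big)=B+\tau Q^\tau,
 \qquad Q^\tau\ge c,\quad \|Q^\tau\|_{C^2}\le C.
\end{equation}
\end{lemma}
\begin{proof}
On $\Omega$, $E=NB$ and $F=N(2B-1)$ with $0<B\le1$. The matrix $(F,E)$ has
rank $n$ on the compact set $\overline\Omega$, so $N^{-1}$ is bounded.
Symmetry follows from $EF^T=FE^T$. The Riccati identity along a ray reads
$s\partial_sH(x,sp)=H-E^{-1}E^{-T}$. Since $BE^{-1}=N^{-1}$,
\[
 s\partial_sB(x,sp)=2B^2-B-N^{-1}N^{-T}\le B-c.
\]
Hence $\partial_s(B/s)\le-c/s^2$. Integration from $(1+\tau)^{-1}$ to $1$
gives $Q^\tau\ge c$. The $C^2$ bound follows from the smoothness of $B$.
\end{proof}

Radial shortening is used in a similar way in \cite{OAI2}. Let subscripts
denote derivatives in $p$. Differentiating $B^{-1}$ twice gives, on
$\Omega$,
\begin{equation}\label{eq:max}
 \SSS(Bv,\eta)=\max_\beta\mathcal Q(v,\eta,\beta),\qquad
 \mathcal Q=-B_{\eta\eta}[v]-4B_\eta[v,\beta]-2B[\beta].
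\end{equation}

\subsection{A determinant inequality}
For the rest of this section assume $\MTW(0,C_0)$. Fix $x$, and write
$B_i=B(x,p_i)$.

\begin{lemma}\label{lem:chord}
Let $p_0,p_1\in\overline{I(x)}$, $\delta=p_1-p_0$ and $\tau>0$. There is a
linear map $v\mapsto z$ such that
\[
 \mathcal G(B):=B_1[v+z]-B_0[v]-2B_0[v,z]-B_\delta(p_0)[v]
\]
satisfies
\begin{equation}\label{eq:chord}
 \mathcal G(B)+c\tau|z|^2
 \le C\tau|\delta|^2|v|^2+C|\delta||v|\,|B_0[v,\delta]|.
\end{equation}
\end{lemma}
\begin{proof}
For $\tau\ge1$ take $z=0$ and use Taylor's formula. For $\tau<1$ put
$\xi=B_0^\tau v$ and $v+z=(B_1^\tau)^{-1}\xi$. By convexity the segment
$(1+\tau)^{-1}[p_0,p_1]$ lies in $I(x)$. So \eqref{eq:mtw} shows that
$f(s)=B^\tau(x,p_0+s\delta)^{-1}[\xi]$ satisfies
$f''\ge-C_0|\xi||\delta||\langle\xi,\delta\rangle|$. Direct substitution
gives
\[
 \mathcal G(B^\tau)=f(0)+f'(0)-f(1)
 \le C|v||\delta|\big(|B_0[v,\delta]|+\tau|v||\delta|\big).
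\]
Also $\mathcal G(B^\tau)=\mathcal G(B)+\tau\mathcal G(Q)$ with $Q=Q^\tau$,
and \eqref{eq:push} gives
\[
 \mathcal G(Q)=(Q_1-Q_0-Q_\delta(p_0))[v]+2(Q_1-Q_0)[v,z]+Q_1[z]
 \ge c|z|^2-C|\delta|^2|v|^2.\qedhere
\]
\end{proof}

The next lemma needs no lower bound for the matrices or the weights.

\begin{lemma}\label{lem:det}
Let $p_1,\dots,p_k\in\overline{I(x)}$ with $k\le n+1$, and let
$p_0=\sum m_ip_i$, where $m_i>0$ and $\sum m_i=1$. Put
$\mathcal E=\operatorname{span}\{p_i-p_0\}$ and $\theta=\max|p_i-p_0|$.
Let $L_0,\dots,L_k$ be symmetric matrices with $P_i=B_i-L_i>0$ and
\begin{equation}\label{eq:L}
 L_0\Big[\sum m_iZ_i+\zeta\Big]\le\sum m_iL_i[Z_i]
 \quad\hbox{for all }Z_1,\dots,Z_k\hbox{ and all }\zeta\in\mathcal E.
\end{equation}
If $0<\theta\le c$, then
\[
 \sum m_i\log\det P_i\le\log\det P_0+C\sqrt\theta .
\]
\end{lemma}
\begin{proof}
Let $e$ be a unit eigenvector of $P_0$ with eigenvalue $\mu$, and put
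$\kappa=\mu/\theta$. Given $v$, let $z_i$ be supplied by
Lemma~\ref{lem:chord} for $p_0,p_i$ and $\tau=\kappa/m_i$. Let
$\kappa\zeta$ be the orthogonal projection of $B_0v$ on $\mathcal E$. Set
\[
 Z_i=v+z_i,\qquad Z_0=\sum m_iZ_i+\zeta .
\]
Since $B_0\ge0$,
\[
 B_0[Z_0]\ge B_0[v]+2\sum m_iB_0[v,z_i]+2\kappa|\zeta|^2.
\]
Average \eqref{eq:chord} with the weights $m_i$. The derivatives of $B$
cancel, and $|B_0[v,p_i-p_0]|\le\kappa\theta|\zeta|$. After subtracting
\eqref{eq:L} we obtain
\[
 \sum m_iP_i[Z_i]+c\kappa\Big(\sum|z_i|^2+|\zeta|^2\Big)
 \le P_0[Z_0]+C\kappa\theta^2|v|^2.
\]
As $|v|\le|Z_0|+\sum|z_i|+|\zeta|$ and $\theta$ is small, we may replace
$|v|$ by $|Z_0|$ on the right. The linear map $v\mapsto Z_0$ is therefore
injective. Choose $v$ with $Z_0=e$. Then
\[
 \sum m_iP_i[Z_i]\le(1+C\theta)\mu,\qquad |Z_i-e|\le C\sqrt\theta .
\]
Do this for each member $e^j$ of an orthonormal eigenbasis, obtaining
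vectors $Z_i^j$. Hadamard's inequality gives
$(1-C\sqrt\theta)\det P_i\le\prod_jP_i[Z_i^j]$. Take logarithms, average
in $i$, and apply Jensen's inequality.
\end{proof}

\subsection{The gradient modulus}
By a \emph{smooth solution} we mean a potential $u\in C^\infty(M)$ with
$\nabla u(x)\in I(x)$ for all $x$ which solves \eqref{eq:problem}. It
satisfies $\nabla^2u>-H\ge-1$.

\begin{lemma}\label{lem:grad}
Smooth solutions in the a priori class are bounded in $C^{1,\alpha_0/4}(M)$.
\end{lemma}
\begin{proof}
By \eqref{eq:holder}, $|\nabla u|=d(\cdot,T(\cdot))$ is bounded in
$C^{\alpha_0}$. In normal coordinates at $x$, $\tilde u=u+C|X|^2$ is convex
on a fixed ball. Consider the slopes $a$ for which
$\tilde u\ge\tilde u(0)+a\cdot X-r$ on that ball. They form a convex set,
which contains $D\tilde u(X)$ for $|X|\le cr$. For each such $a$, a minimum
point of $\tilde u-a\cdot X+|X|^2$ satisfies $|X|^2\le r$ and
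$D\tilde u(X)=a-2X$. Hence $|a|$ oscillates by at most $Cr^{\alpha_0/2}$ on
this convex set. By the parallelogram law its diameter is at most
$Cr^{\alpha_0/4}$.
\end{proof}

\section{Positively curved quotients}

Let $\pi:G\to M$ be as in Section~1.2. We trivialise $TG$ by left
translation, so that the time-one geodesic flow is $(a,p)\mapsto(ae^p,p)$.
Let $\Pi(a)$ be the orthogonal projection of $\mathfrak g$ on the vertical
space at $a$, and let $\partial_Z\Pi$ be its derivative along the
left-invariant field $Z$. The flow preserves the horizontal bundle
$\mathcal H=\{(a,p):\Pi(a)p=0\}$. We identify $T_xM$ with the horizontal
space at a point $a\in\pi^{-1}(x)$.

\subsection{The index form}
Let $p\in I(x)$ and $y=\exp_xp$. A path ending at $ae^p$ can be written as
$b(t)e^{tp}$ with $b(1)=a$. Its energy satisfies
\begin{equation}\label{eq:energy}
 \frac12\int_0^1|b^{-1}b'+p|^2\,dt\ge c(\pi b(0),y),
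\end{equation}
with equality for horizontal lifts of minimizing geodesics. Take
$b=ae^{\varepsilon X}$ with $X(1)=0$, so that
$b^{-1}b'=\varepsilon X'-\frac12\varepsilon^2[X,X']+O(\varepsilon^3)$.
The second-order terms in \eqref{eq:energy} give
\begin{equation}\label{eq:index}
 H(x,p)[\xi]=\min\{\mathcal I_p(X,X):X(1)=0,\ d\pi X(0)=\xi\},
\end{equation}
where $\mathcal I_p(X,X)=\int_0^1|X'|^2+\mathcal K_p(X,X)$ and
\[
 \mathcal K_p(X,X)=-\int_0^1\langle p,[X,X']\rangle
   +\langle p,\nabla d\pi(X(0),X(0))\rangle .
\]
The minimum is attained by the variation field of the horizontal lifts,
ending at $ae^p$, of the geodesics from $\exp_x(\varepsilon\xi)$ to $y$.
Since $\mathcal K_p$ is linear in $p$, \eqref{eq:index} recovers the
inequality $\SSS\ge0$ of \cite{LPZ}.

Call a field $U$ \emph{admissible} if $U(1)=0$ and $U(0)$ is vertical.
For a vertical vector $U_0$, differentiation of the vertical field
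$\Pi U_0$ gives
$\nabla d\pi(Z,U_0)=-d\pi\big((\partial_Z\Pi)U_0+\frac12[Z,U_0]\big)$.
Polarising and integrating by parts, we find for admissible $U$
\begin{equation}\label{eq:K}
 \mathcal K_p(X,U)=\int_0^1\langle[p,X'],U\rangle
  -\langle(\partial_{X(0)}\Pi)p,U(0)\rangle .
\end{equation}
The vector $(\partial_Z\Pi)p$ is vertical because $p$ is horizontal. With
$Z=X(0)$ and $q=X'(0)$, the minimizer in \eqref{eq:index} therefore
satisfies
\begin{equation}\label{eq:EL}
 X''=[p,X'],\qquad X(1)=0,\qquad \Pi q+(\partial_Z\Pi)p=0.
\end{equation}
The last equation says that $(Z,q)$ is tangent to $\mathcal H$ at $(a,p)$.

\begin{proposition}\label{prop:strict}
If the quotient $M$ has positive sectional curvature, there is $\kappa>0$
such that
\begin{equation}\label{eq:strict}
 \SSS(\xi,\eta)+\langle\xi,\eta\rangle^2\ge\kappa|B^{-1}\xi|^2|\eta|^2
 \quad\hbox{on }\Omega.
\end{equation}
\end{proposition}
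\begin{proof}
Let $X$ be the minimizer in \eqref{eq:index}. It corresponds to the Jacobi
field $Y$ on $M$ with $Y(0)=\xi$ and $Y(1)=0$, and
$|Y'(1)|\le|X'(1)|=|q|$. Since $B^{-1}\xi=2Y(0)+Y'(0)$, we have
$|B^{-1}\xi|\le C|q|$. If \eqref{eq:strict} fails, there is thus a sequence
with $|q|=|\eta|=1$ along which $\SSS\to0$ and
$\langle\xi,\eta\rangle\to0$.

For admissible $U$ we have
$H(x,p+s\eta)[\xi]\le\mathcal I_{p+s\eta}(X+sU,X+sU)$, with equality at
$s=0$. Hence
\[
 \SSS(\xi,\eta)\ge-4\mathcal K_\eta(X,U)-C\int_0^1|U'|^2 .
\]
Pass to a subsequence along which $a,p,\eta,q$ converge. By \eqref{eq:EL},
$X$ converges smoothly. The limit satisfies \eqref{eq:EL},
$\langle Z,\eta\rangle=0$, and $\mathcal K_\eta(X,U)=0$ for all admissible
$U$. By \eqref{eq:K},
\[
 [\eta,X']=0,\qquad(\partial_Z\Pi)\eta=0.
\]
It follows that $\langle X',\eta\rangle$ is constant. Its integral is
$-\langle Z,\eta\rangle=0$, so $q$ and $\eta$ are orthonormal. Moreover the
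same field $X$ solves \eqref{eq:EL} with $p$ replaced by $p_s=p+s\eta$,
for every real $s$.

Put $a_s=ae^{p_s}$. The differential of the geodesic flow at $(a,p_s)$
sends $(Z,q)$ to $(0,q)$, because
\[
 Z+\int_0^1e^{t\AD p_s}q\,dt=X(1)=0.
\]
As the flow preserves $\mathcal H$, both $p_s$ and $q$ are horizontal at
$a_s$. Differentiate the identity $\Pi(a_s)q=0$ in $s$. Since
$\eta=(p_s-p)/s$ and $e^{-t\AD p_s}$ is an isometry fixing $p_s$,
\[
 a_s^{-1}\frac{da_s}{ds}=\int_0^1e^{-t\AD p_s}\eta\,dt=\eta+O(1/s).
\]
At a limit point of $a_s$ as $s\to\infty$ we conclude that
\[
 \Pi\eta=\Pi q=0,\qquad(\partial_\eta\Pi)q=0,\qquad[\eta,q]=0.
\]
The O'Neill tensor on this pair equals
$\Pi\big(\frac12[\eta,q]-(\partial_\eta\Pi)q\big)=0$, and the curvature of
the plane in $G$ is $\frac14|[\eta,q]|^2=0$. By O'Neill's formula its
projection has zero curvature in $M$, a contradiction.
\end{proof}

\subsection{Perturbation of the metric}
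\begin{proposition}\label{prop:open}
If a positively curved metric $g$ satisfies \eqref{eq:strict}, then all
smooth metrics sufficiently close to $g$ in $C^4$ satisfy it with
$\kappa/2$.
\end{proposition}
\begin{proof}
We first show that, for unit $v,\eta$,
\begin{equation}\label{eq:closed}
 \sup_\beta\mathcal Q(v,\eta,\beta)+B[v,\eta]^2\ge\kappa
 \quad\hbox{on all of }\overline\Omega.
\end{equation}
Form $\mathcal Q^\tau$ from $B^\tau$ as in \eqref{eq:max}. Inequality
\eqref{eq:strict} at $p/(1+\tau)$ gives
$\max_\beta\mathcal Q^\tau\ge\kappa-B[v,\eta]^2-C\tau$. By
\eqref{eq:push},
\[
 \mathcal Q-\mathcal Q^\tau\ge\tau(2c|\beta|^2-C|\beta|-C)\ge-C\tau
\]
for every $\beta$. Letting $\tau\to0$ proves \eqref{eq:closed}.

Suppose that $g_j\to g$ in $C^4$ and that the assertion fails at
$(x_j,p_j)\in\Omega_{g_j}$, for unit vectors $\eta_j$ and
$v_j=B_{g_j}^{-1}\xi_j$. Pass to a convergent subsequence. Limits of
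minimizing geodesics are minimizing, so the limit point lies in
$\overline\Omega_g$. The matrices $E,F$ and their first two
$p$-derivatives are determined by linear differential equations involving
at most two derivatives of the curvature. They converge, and by
Lemma~\ref{lem:B} so do $B$ and its first two $p$-derivatives. Choose
$\beta$ at the limit point with $\mathcal Q+B[v,\eta]^2>\kappa/2$. This
strict inequality persists for large $j$, and \eqref{eq:max} for $g_j$
gives a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:1}]
Since $|B^{-1}\xi|\ge|\xi|$, the two propositions show that (a) implies
(c). Clearly (c) implies (b) and (d). Taking $p=0$ shows that (b) implies
(a). If (a) fails, an arbitrarily small conformal change produces a plane
of negative curvature, so (d) fails.
\end{proof}

\section{The global Sobolev estimate}

In this section and in Section~5.1, $u$ is a smooth solution in the a
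priori class, and constants depend only on $\mathcal D$ unless indicated.
We write
\[
 W[\phi]=\nabla^2\phi+H(\cdot,\nabla\phi),\qquad
 \mathcal J[\phi]=J(\cdot,\nabla\phi)\det W[\phi],\qquad
 h=\log\mathcal J[u]=\log\frac{\rho_0}{\rho_1\circ T}.
\]
The parameter $t$ is always below a small uniform threshold.

\subsection{Envelopes and contact simplices}
Define
\[
 \phi_t(x)=\max_{x'}\Big[u(x')-\frac{c(x,x')}t\Big],\qquad
 u_t(x')=\min_x\Big[\phi_t(x)+\frac{c(x,x')}t\Big],
\]
and put $\Sigma_t=\{u_t>u\}$ and $\sigma(t)=\max(u_t-u)$. The function
$u_t$ is the infimum of the functions $c(x,\cdot)/t+a$ lying above $u$.
This and the semigroup property of inf-convolution give
\[
 u\le u_{t/2}\le u_t\le u+Ct,\qquad\nabla^2u_t\le1/t .
\]
Since $\phi_t$ is a supremum of functions $-c(\cdot,y)/(1+t)+a$, it is
uniformly Lipschitz and $\nabla^2\phi_t\ge-1$. The minimum defining
$u_t(x')$ is therefore attained at a unique point, which lies within $Ct$
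of $x'$ and depends continuously on $(x',t)$.

Fix $x_0\in\Sigma_t$ with minimum point $x$, and write $x_0=\exp_x(tp_0)$.
Then $p_0$ is a subgradient of $\phi_t$ at $x$. By Carath\'eodory's theorem,
\[
 p_0=\sum_{i=1}^km_ip_i,\qquad m_i>0,\quad\sum m_i=1,\quad k\le n+1,
\]
where each $x_i=\exp_x(tp_i)$ attains the maximum defining $\phi_t(x)$. Put
\[
 \gamma_i(s)=\exp_x(sp_i),\quad\delta_i=p_i-p_0,\quad
 V=\sum m_i|\delta_i|^2,\quad\mathcal E=\operatorname{span}\{\delta_i\}.
\]
Tensors at $x_i$ are transported to $x$ along $\gamma_i$. For $i\ge1$,
maximality gives $\nabla u(x_i)=\gamma_i'(t)$ and
$\nabla^2u(x_i)\le1/t$.

\begin{lemma}\label{lem:simplex}
We have $0<V\le6\sigma(2t)/t$, and $(1+t)p_i\in\overline{I(x)}$ for
$0\le i\le k$.
\end{lemma}
\begin{proof}
By definition $u_t(x_0)=\sum m_iu(x_i)-tV/2$, so $V>0$. On bounded sets the
function $p\mapsto u_{2t}(\exp_xtp)$ has Hessian at most
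$t/2+Ct^2\le2t/3$. Hence
$u_{2t}(x_0)\ge\sum m_iu(x_i)-tV/3\ge u(x_0)+tV/6$.
For $i\ge1$, a vertical translate of $-c(\cdot,T(x_i))$ supports $u$ at
$x_i$. So $x_i$ minimizes $c(x,\cdot)/t+c(\cdot,T(x_i))$, and $\gamma_i$
is minimizing on $[0,1+t]$. The case $i=0$ follows from convexity of
$I(x)$.
\end{proof}

We next construct smooth lower barriers for $u_t$. Write the Hessian of
$c/t$ at $(x,\exp_xtp)$ as
\[
 \begin{pmatrix}H_t&-\Gamma\\-\Gamma^T&H_t^*\end{pmatrix},
 \qquad\hbox{and put}\quad
 \mathcal R_p(S)=H_t^*-\Gamma^T(S+H_t)^{-1}\Gamma .
\]
The map $\mathcal R_p$ carries Hessians from time $0$ to time $t$ along the
Hamilton--Jacobi flow. Each of $H_t,H_t^*,\Gamma$ equals $1/t+O(t)$ and
has $p$-derivative $O(t)$. Hence $|\partial_p\mathcal R_p(S)|\le C$ for
$S\ge-3/2$, and $\mathcal R_p(-3/2)=-3/2+O(t)$.

For small $\varepsilon>0$, replace $u$ by
$u-\varepsilon c(\cdot,x_i)$ in the definition of $\phi_t$. The maximum at
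$x_i$ becomes nondegenerate. Its local continuation is a smooth function
$\varphi_i(x',t')\le\phi_{t'}(x')$, with equality at $(x,t)$, which solves
$\partial_t\varphi_i=\frac12|\nabla\varphi_i|^2$. At $(x,t)$ its gradient
is $p_i$, and its Hessian $S_i$ satisfies
\begin{equation}\label{eq:Si}
 \mathcal R_{p_i}(S_i)=\nabla^2u(x_i)-\varepsilon,\qquad S_i\ge-3/2 .
\end{equation}
Since all weights are positive,
\[
 \varphi_*=\sum m_i\varphi_i
 +\frac1{2\varepsilon}\sum_{i<j}(\varphi_i-\varphi_j)^2\le\max_i\varphi_i
\]
near $(x,t)$. The spatial Hessian of $\varphi_*$ there is
\begin{equation}\label{eq:Sstar}
 S_*=\sum m_iS_i+\frac1\varepsilon\sum_{i<j}(p_i-p_j)\otimes(p_i-p_j).
\end{equation}
Let $\psi(x',t')$ be the local minimum of
$\varphi_*(\cdot,t')+c(\cdot,x')/t'$ near $x$. It is smooth. By continuity
of the minimum point, it touches $u_{t'}(x')$ from below at $(x_0,t)$,
where
\begin{equation}\label{eq:psi}
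 \nabla\psi=\gamma_0'(t),\qquad\nabla^2\psi=\mathcal R_{p_0}(S_*),
 \qquad\partial_t\psi=V/2 .
\end{equation}
Now differentiate twice along
$\tau\mapsto(\exp_x(-\tau(p_0+a)),t+\tau)$, using the Hamilton--Jacobi
equations for $\varphi_i$ and $c/t$. With $H_t$ evaluated at $p_0$, this
gives
\begin{equation}\label{eq:psitt}
 \partial_t^2\psi=\min_a\Big\{\sum m_iS_i[\delta_i-a]+H_t[a]
 +\frac1{4\varepsilon}\sum_{i<j}
 \big(|\delta_i-a|^2-|\delta_j-a|^2\big)^2\Big\}.
\end{equation}

We say that a convex function $\chi\in C^2$ \emph{touches at} $(x_0,t)$ if
$x_0\in\Sigma_t$ and $u_{t'}(x')-u(x')-\chi(t')$ has a local maximum there.

\begin{lemma}\label{lem:gain}
Along a sequence $\varepsilon\to0$, the matrix $\nabla^2\psi$ converges to
a matrix $R$ with an eigenvalue at least $1/t-C$, and
\begin{equation}\label{eq:R}
 R\ge\sum m_i\nabla^2u(x_i)+\Delta-C\sqrt V,\qquad\Delta\ge0.
\end{equation}
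If $\chi$ touches at $(x_0,t)$, then $\nabla u(x_0)=\gamma_0'(t)$,
$\nabla^2u(x_0)\ge R$, and
\begin{equation}\label{eq:gain}
 V=2\chi'(t),\qquad
 t\TR\Delta\ge\frac{c\,\chi'(t)}{2\chi'(t)+t\chi''(t)} .
\end{equation}
\end{lemma}
\begin{proof}
Evaluate $H_t,\Gamma$ at $p_0$, and put $A_i=(S_i+H_t)^{-1}$ and
$A_*=(S_*+H_t)^{-1}$. These lie between $0$ and $2t$, so we may assume
that they converge. Convexity of matrix inversion gives
$A_*\le\bar A=\sum m_iA_i$. By \eqref{eq:Sstar}, the limit of $A_*$
vanishes on $\mathcal E\ne0$, which gives the large eigenvalue. Moreover
\[
 \mathcal R_{p_0}(S_*)=\sum m_i\mathcal R_{p_0}(S_i)
   +\Gamma^T(\bar A-A_*)\Gamma .
\]
Let $\Delta$ be the limit of the last term. Then \eqref{eq:R} follows from
\eqref{eq:Si} and the bound on $\partial_p\mathcal R_p$.

If $\chi$ touches, then $\psi-u-\chi$ has a local maximum. By
\eqref{eq:psi}, only the trace bound remains to be proved. Since
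$\partial_t^2\psi\le\chi''$, the minimizers $a_\varepsilon$ in
\eqref{eq:psitt} are bounded. At a limit point $a$, the length
$|\delta_i-a|$ is independent of $i$. The projections $z_i$ of
$\delta_i-a$ on $\mathcal E$ then have a common length $r$, and
$r^2\ge V$. Because $\sum m_i\delta_i=0$ and $H_t\le1/t$,
\eqref{eq:psitt} also gives
\[
 \sum m_iA_i^{-1}[\delta_i-a_\varepsilon]\le\chi''+V/t .
\]
By Cauchy--Schwarz we obtain in the limit
\[
 r^4\le(\chi''+V/t)\sum m_iA_i[z_i]
 \le(\chi''+V/t)\,r^2\TR(\bar A|_{\mathcal E}).
\]
Finally $\TR(\bar A|_{\mathcal E})\le\TR(\bar A-A_*)\le Ct^2\TR\Delta$.
\end{proof}

Off $\Sigma_t$, the function $u$ itself is a lower barrier for $u_t$. Thus
$u_t$ is semiconvex as well as semiconcave. So $u_t\in C^{1,1}$, and
$\nabla^2u_t\ge R$ almost everywhere in $\Sigma_t$.

\subsection{Separation from the cut locus}
\begin{proposition}\label{prop:decay}
For every $\nu>1$ we have $\sigma(t)\le C_\nu t^\nu$. The graph of
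$\nabla u$ lies in a compact subset of $\Omega$ depending only on
$\mathcal D$.
\end{proposition}
\begin{proof}
Suppose that $\chi=bt^\nu$, $b>0$, touches at $(x_0,t)$. All vectors
$\gamma_i'(t)$, including $i=0$, are then gradients of $u$. By
Lemma~\ref{lem:grad}, $\theta=\max|\delta_i|\le Ct^{\alpha_0/4}$.
Put $\ell=1+t$.

Given a symmetric matrix $S\ge-3/2$, consider the Jacobi fields along
$\gamma_i$ with $Y'(t)=SY(t)$. Set $Z=\ell Y'+2Y$. Then
$Y(t)=(\ell S+2)^{-1}Z(t)$, and this matrix is uniformly bounded. For
$0\le s\le t$ it follows that $Z(s)=(1+O(t))Z(t)$ and
\[
 Y(s)=L_i(S,s)Z(s)
\]
with a symmetric matrix $L_i(S,s)$, continuous in $(S,s)$. If $S>S'$, the
two spaces of Jacobi fields intersect trivially. So $L_i(S',s)-L_i(S,s)$
is never singular. It is positive at $s=t$, and hence at $s=0$.

Put $L_i=L_i(\nabla^2u(x_i),0)$. Let $B_i,N_i$ be the values of $B,N$ at
$(x,\ell p_i)$, which lies in $\overline\Omega$ by
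Lemma~\ref{lem:simplex}. Every Jacobi field along $\gamma_i$ satisfies
\begin{equation}\label{eq:end}
 Y(\ell)=N_i\big(B_iZ(0)-Y(0)\big).
\end{equation}
The fields vanishing at $\ell$ correspond to
$S'=-H(x_i,\nabla u(x_i))<\nabla^2u(x_i)$. Therefore
$B_i=L_i(S',0)>L_i$. Since $DT(x_i)$ sends $Y(t)$ to $Y(\ell)$,
\eqref{eq:end} gives, for $0\le i\le k$,
\begin{equation}\label{eq:jac}
 h(x_i)=\log|\det N_i|+\log\det(B_i-L_i)
 +\log\det(\ell\nabla^2u(x_i)+2)+O(t).
\end{equation}

We check \eqref{eq:L}. By \eqref{eq:Si}, $(\ell S_i+2)^{-1}\to L_i$ as
$\varepsilon\to0$ for $i\ge1$. From
$\nabla^2u(x_0)\ge\mathcal R_{p_0}(S_*)\ge-3/2$ and the monotonicity just
proved, $L_0\le(\ell S_*+2)^{-1}$. By \eqref{eq:Sstar} and
Cauchy--Schwarz, for $\zeta\in\mathcal E$,
\[
 (\ell S_*+2)^{-1}\Big[\sum m_iZ_i+\zeta\Big]
 \le\sum m_i(\ell S_i+2)^{-1}[Z_i]+o(1)\qquad(\varepsilon\to0).
\]
So Lemma~\ref{lem:det} applies to the second term in \eqref{eq:jac}. The
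first term varies by $O(\theta)$. For the third, the average of
$\ell\nabla^2u(x_i)+2$ over $i\ge1$ lies between $1/2$ and $C/t$, and we
use \eqref{eq:R}, \eqref{eq:gain} and concavity of $\log\det$. Together
these give
\[
 \frac c{\nu+1}\le h(x_0)-\sum m_ih(x_i)+C(\sqrt\theta+t)
 \le C\big(\omega(\theta)+\sqrt\theta+t\big).
\]
Here we used that $x_i$ and $T(x_i)$ are Lipschitz functions of $p_i$.
The inequality is false for $t\le t_\nu$, where $t_\nu>0$ depends only on
$\nu,\mathcal D$. Choose $b$ with $bt_\nu^\nu\ge\sigma(t_\nu)$. Then
$\sigma(t)-bt^\nu$ has no positive maximum in $(0,t_\nu)$, which proves
the decay.

Second differences of $u$ with step $r$ now lie between $-r^2$ and
$r^2/t+2C_\nu t^\nu$. Taking $\nu=3$ and $t=\sqrt r$ bounds $u$ in
$C^{1,1/2}$. If the second assertion failed, a limit of solutions would
give $u\in C^{1,1/2}$ supported at $x$ by $-c(\cdot,y)+a$, where
$y=\exp_xp$ and $p=\nabla u(x)\in\partial I(x)$. Differentiability
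excludes a second minimizing geodesic. Hence $(d\exp_x)_p\xi=0$ for a unit
vector $\xi$. Put $z_s=\exp_x((p+s\xi)/2)$. The smooth function
$d^2(x,z_s)+d^2(z_s,y)-c(x,y)$ is nonnegative and has zero $2$-jet at
$s=0$, so it is $O(s^4)$. Since
$c(\cdot,y)\le d^2(\cdot,z_s)+d^2(z_s,y)$,
\[
 u(\exp_xr\xi)-u(x)-r\langle p,\xi\rangle\ge rs-Cs^4-Cr^2 .
\]
With $s=cr^{1/3}$ the right side is at least $cr^{4/3}$ for small $r$.
This contradicts $u\in C^{1,1/2}$.
\end{proof}

\subsection{The measure of the noncontact sets}
The function $u_t-u$ is nonnegative, with Hessian at most $C/t$. Together
with Lemma~\ref{lem:simplex} this gives, for every $\nu$,
\begin{equation}\label{eq:small}
 \|\nabla u_t-\nabla u\|_\infty^2+V\le C\sigma(2t)/t=O(t^\nu).
\end{equation}
For small $t$, all points $(x_i,\gamma_i'(t))$ therefore lie in a fixed
compact subset of $\Omega$, where $H$ and $\log J$ are Lipschitz. For
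$i\ge1$ we have $W[u](x_i)\le C/t$, and so $W[u](x_i)\ge ct^{n-1}$ by the
equation. Thus \eqref{eq:R} implies
\begin{equation}\label{eq:W}
 R+H(x_0,\gamma_0'(t))\ge(1-Ct^{1-n}\sqrt V)\sum m_iW[u](x_i)+\Delta .
\end{equation}

\begin{proposition}\label{prop:sobolev}
For every $p<\infty$, $\|u\|_{W^{2,p}(M)}\le C_p$.
\end{proposition}
\begin{proof}
Below, $o(1)$ refers to $t\to0$ and is uniform in the class. By
\eqref{eq:small}, \eqref{eq:W} and the uniform continuity of $h$, almost
everywhere on $M$ we have
\[
 W[u_t]\ge ct^{n-1},\qquad\mathcal J[u_t]\ge(1-o(1))e^h .
\]
Off $\Sigma_t$ this holds because the derivatives of $u_t$ and $u$ agree
almost everywhere. The same bounds hold for $u_{t/2}$.

Let $\phi=(u_t+u_{t/2})/2$. By \eqref{eq:small},
$W[\phi]\ge(\frac12-o(1))(W[u_t]+W[u_{t/2}])$. Almost everywhere in
$\Sigma_{t/2}$, the matrix $W[u_{t/2}]$ has an eigenvalue at least
$2/t-C$, whereas $W[u_t]\le1/t+1$. One eigenvalue $\mu$ of the first
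relative to the second is thus at least $3/2$, and then
$(1+\mu)/(2\sqrt\mu)\ge1.02$. Simultaneous diagonalisation gives
\[
 \mathcal J[\phi]\ge(1-o(1))\big(1+0.02\cdot\mathbf1_{\Sigma_{t/2}}\big)e^h .
\]
The maps $\exp\nabla\phi$ and $T$ are Lipschitz and homotopic to the
identity. By the degree formula, applied on the orientation cover if
necessary, their Jacobians have the same integral. They agree almost
everywhere off $\Sigma_t$, so
$\int_{\Sigma_t}\mathcal J[\phi]=\int_{\Sigma_t}e^h$. Consequently
\[
 |\Sigma_{t/2}|\le o(1)|\Sigma_t|,
\]
and $|\Sigma_t|\le C_\nu t^\nu$ for every $\nu$. Since $\nabla^2u\ge-1$
everywhere and $\nabla^2u\le1/t$ off $\Sigma_t$, the estimate follows.
\end{proof}

\section{The global H\"older estimate}

\subsection{The Hessian bound}
\begin{proposition}\label{prop:schauder}
The estimate in Theorem~\ref{thm:3} holds for smooth solutions.
\end{proposition}
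\begin{proof}
Constants may now depend on $\alpha$ and the $C^\alpha$ norms. If $\chi$
touches at $(x_0,t)$, then $|h(x_i)-h(x_0)|\le C|\delta_i|^\alpha$. Take
determinants in \eqref{eq:W} and use \eqref{eq:gain}. For small $t$ we get
\begin{equation}\label{eq:ode}
 0<\frac{\chi'}{2\chi'+t\chi''}
 \le C\big(V^{\alpha/2}+t^{1-n}\sqrt V\big)
 \le Ct^{1-n}(\chi')^{\alpha/2}.
\end{equation}
Put $\nu=1+2/\alpha$, and choose
\[
 \chi(t)=\sigma(2t_1)\,(t/t_1-1)_+^\nu .
\]
If $\sigma(t_1)>0$, then $\sigma-\chi$ has a positive maximum in
$(0,2t_1)$. There $\chi'=V/2>0$, so $s=t/t_1-1\in(0,1)$. Inequality
\eqref{eq:ode} becomes
\[
 cs\le Ct_1^{1-n}\big(\sigma(2t_1)/t_1\big)^{\alpha/2}s .
\]
By Proposition~\ref{prop:decay} this is false for a uniform small $t_1$.
Hence $u=u_{t_1}$ and $\nabla^2u\le1/t_1$.

The logarithm of \eqref{eq:problem} is now a uniformly elliptic equation,
smooth and concave in the Hessian. The field $H(x,\nabla u)$ and the map
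$T$ are Lipschitz, and the right side is bounded in $C^\alpha$. The
Evans--Krylov and Schauder estimates \cite[Chapters 6 and 8]{CC} finish
the proof.
\end{proof}

\subsection{Approximation}
\begin{proof}[Proof of Theorems~\ref{thm:2} and~\ref{thm:3}]
Suppose first that the densities are smooth. Consider the set of
$s\in[0,1]$ for which the pair $(\rho_0,(1-s)\rho_0+s\rho_1)$ has a smooth
solution. It contains $0$. It is closed by Propositions~\ref{prop:decay}
and~\ref{prop:schauder} and linear Schauder theory.

For openness, fix a target density $\rho$. The operator
$u\mapsto\rho(\exp\nabla u)\mathcal J[u]$ takes values of total mass one.
Its linearisation is elliptic without zeroth-order term, so it is an
isomorphism between the mean-zero subspaces of $C^{2,\alpha}$ and
$C^\alpha$. The implicit function theorem gives nearby smooth solutions
of \eqref{eq:problem} for which $T=\exp\nabla u$ is a diffeomorphism.
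They are potentials. Indeed, at a minimum point $x$ of $u+c(\cdot,y)$ the
semiconcave function $c(\cdot,y)$ is differentiable and $T(x)=y$. Thus the
minimum is attained at $T^{-1}(y)$. The set is therefore $[0,1]$.

In general, approximate $\rho_0,\rho_1$ uniformly by smooth probability
densities with comparable bounds and moduli. The normalised potentials
converge uniformly to $u$, by compactness and uniqueness of the optimal
map \cite{McCann}. Propositions~\ref{prop:decay}, \ref{prop:sobolev}
and~\ref{prop:schauder} pass to the limit. Exchanging the densities gives
the same regularity for $T^{-1}$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ALL} O. Alvarez, J.-M. Lasry and P.-L. Lions, \emph{Convex viscosity
solutions and state constraints}, J. Math. Pures Appl. 76 (1997).

\bibitem{Caffarelli} L. Caffarelli, \emph{Interior $W^{2,p}$ estimates for
solutions of the Monge-Amp\`ere equation}, Ann. of Math. 131 (1990).

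\bibitem{CC} L. Caffarelli and X. Cabr\'e, \emph{Fully Nonlinear Elliptic
Equations}, Amer. Math. Soc., 1995.

\bibitem{Cordero} D. Cordero-Erausquin, \emph{Sur le transport de mesures
p\'eriodiques}, C. R. Acad. Sci. Paris 329 (1999).

\bibitem{DG} Ph. Delano\"e and Y. Ge, \emph{Regularity of optimal transport on
compact, locally nearly spherical, manifolds}, J. Reine Angew. Math. 646 (2010).

\bibitem{DR} Ph. Delano\"e and F. Rouvi\`ere, \emph{Positively curved Riemannian
locally symmetric spaces are positively squared distance curved},
Canad. J. Math. 65 (2013).

\bibitem{FKM} A. Figalli, Y.-H. Kim and R. J. McCann, \emph{Regularity of optimal
transport maps on multiple products of spheres}, J. Eur. Math. Soc. 15 (2013).

\bibitem{FR} A. Figalli and L. Rifford, \emph{Continuity of optimal transport maps
and convexity of injectivity domains on small deformations of $\mathbb S^2$},
Comm. Pure Appl. Math. 62 (2009).

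\bibitem{FRV} A. Figalli, L. Rifford and C. Villani, \emph{Nearly round spheres
look convex}, Amer. J. Math. 134 (2012).

\bibitem{IL} H. Ishii and P.-L. Lions, \emph{Viscosity solutions of fully nonlinear
second-order elliptic partial differential equations},
J. Differential Equations 83 (1990).

\bibitem{JLLS} F. Jiang, J. Liu, J. Lu and C. Sun, \emph{Global regularities for the
Dirichlet problem of Monge-Amp\`ere type equations}, arXiv:2611.32891.

\bibitem{KM} Y.-H. Kim and R. J. McCann, \emph{Towards the smoothness of optimal
maps on Riemannian submersions and Riemannian products (of round spheres in
particular)}, J. Reine Angew. Math. 664 (2012).

\bibitem{LL} J.-M. Lasry and P.-L. Lions, \emph{A remark on regularization in
Hilbert spaces}, Israel J. Math. 55 (1986).

\bibitem{LPZ} N. Lebedeva, A. Petrunin and V. Zolotov, \emph{Bipolar comparison},
Geom. Funct. Anal. 29 (2019).

\bibitem{Loeper} G. Loeper, \emph{On the regularity of solutions of optimal
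transportation problems}, Acta Math. 202 (2009).

\bibitem{LoeperSphere} G. Loeper, \emph{Regularity of optimal maps on the sphere:
the quadratic cost and the reflector antenna}, Arch. Ration. Mech. Anal. 199 (2011).

\bibitem{LV} G. Loeper and C. Villani, \emph{Regularity of optimal transport in
curved geometry: the nonfocal case}, Duke Math. J. 151 (2010).

\bibitem{MTW} X.-N. Ma, N. S. Trudinger and X.-J. Wang, \emph{Regularity of
potential functions of the optimal transportation problem},
Arch. Ration. Mech. Anal. 177 (2005).

\bibitem{McCann} R. J. McCann, \emph{Polar factorization of maps on Riemannian
manifolds}, Geom. Funct. Anal. 11 (2001).

\bibitem{OAI1} OpenAI, \emph{Global support and convex injectivity domains under
weak MTW}, preprint, 25 September 2026, github.com/openai/math.

\bibitem{OAI2} OpenAI, \emph{Uniform bi-H\"older transport from weak MTW},
preprint, 25 September 2026, github.com/openai/math.

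\bibitem{TT} C.-L. Terng and G. Thorbergsson, \emph{Submanifold geometry in
symmetric spaces}, J. Differential Geom. 42 (1995).

\bibitem{TW} N. S. Trudinger and X.-J. Wang, \emph{On the second boundary value
problem for Monge-Amp\`ere type equations and optimal transportation},
Ann. Sc. Norm. Super. Pisa 8 (2009).

\bibitem{Villani} C. Villani, \emph{Stability of a 4th-order curvature condition
arising in optimal transport theory}, J. Funct. Anal. 255 (2008).

\bibitem{Ziller} W. Ziller, \emph{Examples of Riemannian manifolds with
non-negative sectional curvature}, Surv. Differ. Geom. 11 (2007).

\end{thebibliography}

\end{document}
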